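\documentclass[letterpaper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{againgates}{Theorem \ref{gates}}
\newtheorem*{againmain}{Theorem \ref{main}}
\newtheorem*{againtables}{Theorem \ref{tables}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\Sg}{\Sigma}
\newcommand{\bd}{\mathsf{bd}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Lower Bounds for Planar Disjoint Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a planar graph on $n$ vertices, with $k$ prescribed pairs of vertices. We prove that, under the Exponential Time Hypothesis, no algorithm decides in time $2^{o(k^2/\log k)}n^{O(1)}$, or in time $n^{o(k/\log k)}$, whether the pairs can be joined by disjoint paths. Hence the known algorithms with running times $2^{O(k^2)}n$ and $n^{O(k)}$ are both optimal up to a factor of $\log k$ in the exponent. The previous lower bound had $\sqrt{k}$ in place of $k^2/\log k$.

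Our reduction is carried out with curves on a surface. It is then transferred to graphs by the untangling theorem of Geelen, Huynh and Richter.
\end{abstract}

\maketitle

\section{Introduction}
In~\cite{gm13}, Robertson and Seymour give a polynomial-time algorithm, for each fixed $k$, that decides whether $k$ given pairs of vertices in a graph can be joined by disjoint paths. For planar graphs, Schrijver~\cite{schrijver} found a quite different algorithm, which searches through the possible homology classes of a solution.

\begin{theorem} \label{xp}
The disjoint paths problem for $k$ pairs in an $n$-vertex planar graph can be solved in time $n^{O(k)}$.
\end{theorem}

Lokshtanov, Misra, Pilipczuk, Saurabh and Zehavi~\cite{lmpsz} reduced the number of classes to be searched to $2^{O(k^2)}$. Cho, Oh and Oh~\cite{coo} then made the dependence on $n$ linear.

\begin{theorem} \label{fpt}
The disjoint paths problem for $k$ pairs in an $n$-vertex planar graph can be solved in time $2^{O(k^2)}n$.
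\end{theorem}

Much less is known in the other direction. The \emph{Exponential Time Hypothesis} (ETH) implies that $3$-SAT with $N$ clauses cannot be solved in time $2^{o(N)}$; see~\cite{ipz}. The planar problem is NP-hard~\cite{lynch}, and the standard reductions exclude a running time of $2^{o(\sqrt{k})}n^{O(1)}$ under ETH. We are not aware of any stronger bound. So it has remained open whether the exponent $k^2$ in Theorem~\ref{fpt} can be lowered to $k$, or even to $\sqrt{k}$, and whether the exponent $k$ in Theorem~\ref{xp} can be lowered to $\sqrt{k}$, as happens for many planar problems. See~\cite{lsz,wz} for background.

In this paper, we answer these questions in the negative. Assuming ETH, neither exponent can be improved by more than a logarithmic factor.

We need some terminology, most of it taken from~\cite{ghr}. A \emph{planar surface} $\Sg$ is a sphere from which finitely many open disks with disjoint closures have been removed. Its boundary is $\bd(\Sg)$, and the components of $\bd(\Sg)$ are \emph{holes}. All figures are piecewise linear and in general position.

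\begin{itemize}
\item A \emph{$\bd(\Sg)$-path} is a simple curve in $\Sg$ that meets $\bd(\Sg)$ exactly in its two ends.
\item A \emph{pattern} $\Pi$ is a set of disjoint \emph{pairs}, consisting of vertices of a graph or of points of $\bd(\Sg)$. These vertices or points are the \emph{terminals}.
\item A \emph{$\Pi$-linkage} is a family of disjoint paths of the graph, or of disjoint $\bd(\Sg)$-paths, one joining each pair of $\Pi$.
\end{itemize}

We will work with the following topological version of the disjoint paths problem.

\begin{definition}
A \emph{gated instance} consists of a planar surface $\Sg$, a pattern $\Pi$ in $\Sg$, and a set of disjoint $\bd(\Sg)$-paths, called \emph{gates}. The gates avoid the terminals, and each has a positive integer \emph{capacity}. A \emph{solution} is a $\Pi$-linkage in $\Sg$ that crosses each gate at most as many times as its capacity.
\end{definition}

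Our first main theorem says that gated instances are a special case of the problem for planar graphs.

\begin{theorem} \label{gates}
Let $I$ be a gated instance with $k$ pairs, $h$ holes and total capacity $C$. In time polynomial in $k+C+3^h$ and the size of the figure, one can construct a planar graph $G$ of maximum degree $3$, and a pattern $\Pi$ of $k$ pairs of degree-$1$ vertices, such that $G$ has a $\Pi$-linkage if and only if $I$ has a solution.
\end{theorem}

The idea comes from Geelen, Huynh and Richter~\cite{ghr}. To show that a vertex is redundant, they forget the graph, untangle a topological linkage by a homeomorphism, and then realize the untangled linkage in a cylindrical grid. We take the same two steps in order to build a graph. This leaves us free to design the reduction with curves alone.

Our second main theorem is the lower bound.

\begin{theorem} \label{main}
Assuming ETH, no algorithm solves the disjoint paths problem for $k$ pairs in an $n$-vertex planar graph in time $(2^kn)^{o(k/\log k)}$. This remains true for graphs of maximum degree $3$ whose terminals have degree $1$.
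\end{theorem}

In particular, the running times $2^{o(k^2/\log k)}n^{O(1)}$ and $n^{o(k/\log k)}$ are both impossible. In such graphs, edge-disjoint paths are vertex-disjoint, so the same bounds hold for the planar edge-disjoint paths problem. They also hold for planar digraphs, by replacing each edge with two opposite arcs.

Adler and Krause~\cite{ak} showed that $k$ paths in a planar graph can be forced to cross a cut $2^{\Omega(k)}$ times; see also~\cite{akklst}, and~\cite{km} for an earlier doubling construction of this kind. Our Lemma~\ref{operations}(iii) is a form of their doubling step. The closest work to ours is that of W{\l}odarczyk and Zehavi~\cite{wz}, who use such constructions to prove lower bounds on kernels. They simulate large demands by few pairs, and they encode a choice of $b$ bits in a homotopy class, at the cost of at least $b$ pairs.

What is new here is that this cost can be shared. We first spend $O(k)$ pairs on forcing certain paths to cross one rectangle exponentially many times, at positions that we prescribe. After that, a \emph{single} further pair makes such a path visit a given hole in the rectangle. It may do so on any one of its passes, and this is a choice of $\Theta(k)$ bits. The positions of the chosen passes can be added and compared with a bounded number of pairs. Thus $O(k)$ pairs simulate $k$ nondeterministic operations on words of $k$ bits.

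Sections~\ref{sec:gates} and~\ref{sec:channels} contain the proof of Theorem~\ref{gates} and our two gadget lemmas. In Section~\ref{sec:lower} we deduce Theorem~\ref{main} from a statement about systems of equations, and that statement is proved in Section~\ref{sec:tables}.

\section{From Gates to Graphs} \label{sec:gates}
We use two results of Geelen, Huynh and Richter. The first is their untangling theorem~\cite[Theorem 1.3]{ghr}. For planar surfaces, the bound of Matou\v{s}ek, Sedgwick, Tancer and Wagner~\cite{mstw} would serve as well.

\begin{theorem} \label{untangle}
Let $\cL$ and $\cM$ be linkages in a surface $\Sg$, with $a$ and $b$ paths respectively. Suppose that they have no end in common and that $\Sg-\cM$ is connected. Then some homeomorphism $\phi$ of $\Sg$ fixes $\bd(\Sg)$ pointwise and satisfies $|\phi(\cL)\cap\cM|\le a(3^b-1)$.
\end{theorem}

The second is from~\cite[Section 3]{ghr}. A pattern on a cycle is \emph{cross-free} if no two of its pairs alternate around the cycle.

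\begin{lemma} \label{grid}
Let $\Pi$ be a cross-free pattern of at most $b$ pairs on a boundary cycle of the cylindrical grid $C_a\,\square\,P_b$. Then the grid has a $\Pi$-linkage.
\end{lemma}

\begin{againgates}
Let $I$ be a gated instance with $k$ pairs, $h$ holes and total capacity $C$. In time polynomial in $k+C+3^h$ and the size of the figure, one can construct a planar graph $G$ of maximum degree $3$, and a pattern $\Pi$ of $k$ pairs of degree-$1$ vertices, such that $G$ has a $\Pi$-linkage if and only if $I$ has a solution.
\end{againgates}

\begin{proof}
Let $\Sg$ and $\Pi$ be the surface and pattern of $I$. Cutting $\Sg$ along the gates leaves at most $C+1$ planar surfaces, which we call \emph{rooms}. A single cut either merges two holes, or splits a surface with $j$ holes into two surfaces with $j+1$ holes between them. So every room has at most $h$ holes.

In each room, choose fewer than $h$ disjoint paths that cut it into a disk, with ends on $\bd(\Sg)$ and away from the gates and terminals. Declare each of these paths to be a gate of capacity $(k+C)3^h$, and call the resulting instance $I'$.

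\begin{claim}
If $I$ has a solution, then so does $I'$.
\end{claim}

\begin{proof}[Subproof]
A solution of $I$ meets each room in a linkage of at most $k+C$ paths. Apply Theorem~\ref{untangle} to this linkage and to the new gates in the room. The homeomorphisms obtained for the various rooms fix the old gates and $\bd(\Sg)$ pointwise. They therefore combine to a homeomorphism of $\Sg$, which maps the given solution to a solution of $I'$.
\end{proof}

The converse is trivial, and every room of $I'$ is a disk. On each gate of $I'$, mark as many points as its capacity. Also mark the terminals. Consider a room with $a$ marked points on its boundary. Draw $C_{a+3}\,\square\,P_{a+3}$ inside it, and join the marked points, in cyclic order, to distinct vertices of the outer cycle. Let $G_0$ be the union of these drawings, with the marked points as vertices.

The graph $G_0$ is embedded in $\Sg$. It meets the gates and $\bd(\Sg)$ only in marked points, and the terminals have degree $1$. Hence every $\Pi$-linkage in $G_0$ is a solution of $I'$. Conversely, given a solution of $I'$, slide its crossings along each gate to marked points. In each room the solution now defines a cross-free pattern, which Lemma~\ref{grid} realizes in the grid. Together these paths form a $\Pi$-linkage in $G_0$.

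Finally, obtain $G$ by splitting each vertex of degree $4$ into two adjacent vertices of degree $3$, respecting the embedding. A linkage in $G_0$ lifts to $G$, and a linkage in $G$ is still a solution of $I'$.
\end{proof}

\section{Linkages in a Channel} \label{sec:channels}
This section provides the two lemmas from which our instances are assembled. Both modify an instance inside a rectangle through which the traffic is already known.

\begin{definition}
Let $I$ be a gated instance on $\Sg$. A \emph{channel of width $W$} is a homeomorphic copy $R\subseteq\Sg$ of a square such that
\begin{itemize}
\item the top and bottom of $R$ lie in $\bd(\Sg)$, and its left and right sides are gates of capacity $W$;
\item $R$ contains no terminal and meets no other gate; and
\item every solution meets $R$ in $W$ paths, each joining the left side to the right side.
\end{itemize}
\end{definition}

These $W$ paths are the \emph{strands} of the solution. We number them $1,\dots,W$ from bottom to top, and call the number of a strand its \emph{position}. They divide $R$ into \emph{lanes} $0,\dots,W$, where lane $p$ is just above strand $p$.

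Let $w=w_1\cdots w_W$ be a word whose letters are pairs of $I$. We say that $R$ \emph{carries} $w$ if $I$ has a solution and, in every solution and for every $p$, strand $p$ belongs to the path joining $w_p$. The reverse of $w$ is written $\overline{w}$.

A \emph{refinement of $I$ in $R$} is an instance obtained by steps of the following kinds:
\begin{itemize}
\item remove an open disk from the interior of $R$, creating a new hole;
\item add a gate contained in $R$;
\item add a pair whose terminals are in $R$;
\item choose points $u,u'$ on a new hole, and replace a pair $\{s,t\}$ of $I$ by the pairs $\{s,u\}$ and $\{u',t\}$.
\end{itemize}
In the last case we say that $\{s,t\}$ must \emph{visit} the hole. No hole is visited more than once. By repeating this step on $\{u',t\}$, we can require a pair to visit several holes in a given order.

Every solution of a refinement \emph{induces} a solution of $I$: put the disks back, join each $u$ to $u'$ across its disk, and discard the paths of the added pairs. So we may still speak of strands and lanes in $R$. The strands use the whole capacity of both sides of $R$. Consequently, \emph{the path of each added pair stays inside $R$, and lies in a single lane}. We use this fact throughout.

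Our first lemma allows us to edit the word that a channel carries.

\begin{lemma} \label{operations}
Let $R$ be a channel carrying $w=w_1\cdots w_W$. For each of the following words, where $1\le p<W$ and $y$ denotes an added pair, some refinement in $R$ has a channel carrying that word:
\begin{enumerate}[\rm (i)]
\item $w_1\cdots w_p$;
\item $w_1\cdots w_p\,y\,w_{p+1}\cdots w_W$;
\item $w\,y\,\overline{w}$.
\end{enumerate}
The refinement adds at most one pair, two holes and six gates, each of capacity at most $2W+1$.
\end{lemma}

\begin{proof}
To \emph{pin} a new hole, join it to the bottom of $R$ by a gate of capacity $p$, and to the top by a gate of capacity $W-p$. If the hole is in lane $\ell$, then strands $1,\dots,\ell$ all cross the lower gate and the other strands all cross the upper gate. Thus $\ell=p$, and each strand makes exactly one such crossing.

For (i), make one hole and pin it twice. Each of the two lower gates is crossed once by each of the strands $1,\dots,p$, and by nothing else. The rectangle between these gates is the required channel.

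For (ii), pin one hole in the left third of $R$ and one in the right third, and let $y$ have a terminal on each. In the middle third, add two gates of capacity $W+1$ from bottom to top. The path of $y$ lies in lane $p$. This path and the $W$ strands must all cross both middle gates, so each does so exactly once. The rectangle between the middle gates is the required channel.

In both cases the refinement has a solution, obtained by drawing the strands horizontally.

For (iii), add two nested gates of capacity $2W+1$, each with both ends on the bottom of $R$. Make a hole $H$ in the half-disk $D$ cut off by the inner gate, and let $y$ have one terminal on $H$ and one on the top of $R$. The left side of Figure~\ref{fig} shows a solution.

In any solution, the path of $y$ lies in lane $W$, and hence so does $H$. Every strand therefore separates $H$ from the bottom of $R$, and so must enter $D$. Thus each strand crosses each new gate at least twice, and the path of $y$ crosses each at least once. By the choice of capacity, these numbers are exact. Inside $D$, the strands form $W$ disjoint arcs that separate $H$ from the bottom, with strand $1$ nearest to the bottom. The path of $y$ enters between the ends of the arc of strand $W$. So the crossings along the inner gate read $w\,y\,\overline{w}$, and the rectangle between the two gates carries this word.
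\end{proof}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.36]
\fill[gray!20] (2,0)--(2,7)--(10,7)--(10,0)--(9,0)--(9,5)--(3,5)--(3,0)--cycle;
\draw[very thick] (0,0)--(12,0) (0,12)--(12,12);
\draw[dashed] (0,0)--(0,12) (12,0)--(12,12);
\draw[dashed] (2,0)--(2,7)--(10,7)--(10,0) (3,0)--(3,5)--(9,5)--(9,0);
\draw (0,9)--(4,9)--(4,1)--(8,1)--(8,9)--(12,9);
\draw (0,10)--(5,10)--(5,2)--(7,2)--(7,10)--(12,10);
\draw (6,12)--(6,3.2);
\draw[very thick,fill=white] (6,3.2) circle (0.35);
\node at (6.6,11) {\small $y$};
\begin{scope}[xshift=16cm]
\draw[very thick] (0,0)--(12,0) (0,12)--(12,12);
\draw[dashed] (0,0)--(0,12) (12,0)--(12,12);
\draw[dashed] (1,0)--(1,3)--(11,3)--(11,0);
\foreach \x in {3.4,4.6,7.4,8.6} \draw[dashed] (\x,5.7)--(\x,12);
\draw (4,4.3)--(4,0) (8,4.3)--(8,0);
\draw[very thick] (3.1,4.3) rectangle (4.9,5.7);
\draw[very thick] (7.1,4.3) rectangle (8.9,5.7);
\node at (4,5) {\scriptsize $F_1$};
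\node at (8,5) {\scriptsize $F_2$};
\draw (0,7)--(1.5,7)--(1.5,0.7)--(2.5,0.7)--(2.5,7)--(5.5,7)--(5.5,0.7)--(6.5,0.7)--(6.5,7)--(9.5,7)--(9.5,0.7)--(10.5,0.7)--(10.5,7)--(12,7);
\foreach \x in {2,6,10} \draw[very thick] (\x,1.7) circle (0.22);
\foreach \x in {4,8} \foreach \y in {9,10.5} \draw[very thick] (\x,\y) circle (0.22);
\end{scope}
\end{tikzpicture}
\caption{Left: Lemma~\ref{operations}(iii) for $W=2$, with the new channel shaded. Right: Lemma~\ref{sum}, showing only the lowest strand and the two added paths. Gates are dashed and $\bd(\Sg)$ is drawn thick.}
\label{fig}
\end{figure}

Our second lemma bounds the sum of three positions. Call a pair \emph{simple} for a channel $R$ if its terminals can be ordered so that, in every solution, its path has exactly one strand in $R$ and traverses that strand from left to right.

\begin{lemma} \label{sum}
Let $R$ be a channel of width $W$ in $I$, let $z_1,z_2,z_3$ be distinct pairs that are simple for $R$, and let $c\ge0$ be an integer. For a solution of $I$, let $p_j$ be the position of the strand of $z_j$. There is a refinement $I'$ of $I$ in $R$ such that
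\begin{enumerate}[\rm (i)]
\item every solution of $I'$ induces a solution of $I$ with $p_1+p_2+p_3\le c$; and
\item every solution of $I$ with $p_1+p_2+p_3\le c$ can be changed inside $R$ to a solution of $I'$.
\end{enumerate}
It has $O(1)$ more pairs, holes and gates than $I$, and the new capacities are $W$ and $2c+2$.
\end{lemma}

\begin{proof}
Identify $R$ with $[0,12]^2$, as on the right side of Figure~\ref{fig}. Let $Q:=[1,11]\times[0,3]$. The refinement is as follows.
\begin{itemize}
\item The left, upper and right sides of $Q$ form one gate $\beta$, of capacity $2c+2$.
\item There are small holes $N_1,N_2,N_3$ in $Q$, with first coordinates $2,6,10$.
\item There are small holes $F_1$ and $F_2$ around $(4,5)$ and $(8,5)$. For $i=1,2$, an added pair has one terminal on $F_i$ and the other at $(4i,0)$.
\item For $i=1,2$, two vertical gates of capacity $W$ join $F_i$ to the top of $R$. We call the region $P_i$ between them a \emph{pocket}, and make two holes in it.
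\item The pair $z_1$ must visit $N_1$ and then a hole in $P_1$. The pair $z_2$ must visit the other hole in $P_1$, then $N_2$, and then a hole in $P_2$. The pair $z_3$ must visit the other hole in $P_2$ and then $N_3$.
\end{itemize}

We first prove (i). The added pairs force $F_1$ and $F_2$ into lane $0$. Hence every strand crosses each of the four vertical gates, and by their capacity it does so exactly once. Let $D^p$ be the closed disk of $R$ above strand $p$. The vertical gates cut $D^p$ into five disks, two of them in the pockets. Let $D^p_1,D^p_2,D^p_3$ be the other three, from left to right, and let $S^p_j$ be the part of strand $p$ in the boundary of $D^p_j$. The paths $S^p_j$ are pairwise disjoint, and $S^{p'}_j\subseteq D^p_j$ whenever $p\le p'$.

\begin{claim}
If $p\le p_j$, then $S^p_j$ crosses $\beta$ at least twice.
\end{claim}

\begin{proof}[Subproof]
The strand of $z_j$ passes through $P_1$ once and then through $P_2$ once. By the prescribed order of its visits, it meets $N_j$ along $S^{p_j}_j$. So $D^p_j$ contains an interior point of $Q$. It does not contain the points of $Q$ close to the bottom of $R$. Hence the boundary of $D^p_j$ meets the interior of $Q$. Apart from $S^p_j$, this boundary lies in the vertical gates and in the top, left and right sides of $R$, all of which avoid $Q$. Thus $S^p_j$ enters $Q$, while both of its ends are outside $Q$.
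\end{proof}

The paths of the two added pairs also cross $\beta$. Therefore $2(p_1+p_2+p_3)+2\le 2c+2$, which proves (i).

For (ii), draw the strands horizontally above height $6$, and draw the two added paths vertically. For $j=1,2,3$, pull strands $1,\dots,p_j$ down into $Q$ as nested fingers, within a narrow vertical band around $N_j$. Do this so that strand $p_j$ runs through $N_j$ and the lower strands pass beneath it. Inside each pocket, an isotopy moves the two relevant strands through their holes. A local twist at each visited hole makes the strand arrive at $u$ and leave at $u'$. The gate $\beta$ is now crossed $2(p_1+p_2+p_3)+2$ times, and each vertical gate is crossed $W$ times.
\end{proof}

By exchanging top and bottom, we can instead impose $\sum_j (W+1-p_j)\le c$. Thus Lemma~\ref{sum} also gives lower bounds on $p_1+p_2+p_3$.

\section{Disjoint Paths in Planar Graphs} \label{sec:lower}
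We now prove Theorem~\ref{main}. It is convenient to pass through an arithmetic problem.

A \emph{table of height $B$} is a sequence $\delta_0,\dots,\delta_{b-1}$ of positive integers, each larger than the sum of the earlier ones, with total less than $2^B$. Its \emph{values} are the $2^b$ subset sums of the sequence. Note that $b\le B$.

\begin{definition}
A \emph{table system} consists of
\begin{itemize}
\item five tables of height $B$;
\item $m$ variables, each ranging over the values of a specified table; and
\item $e$ equations of the form $x+x'+x''=c$, where $x,x',x''$ are distinct variables and $c\ge0$ is an integer.
\end{itemize}
Its \emph{size} is $B+m+e$.
\end{definition}

The size adds the word length to the number of variables, whereas a solution has up to $Bm$ bits. This is the source of the quadratic exponent. We obtain Theorem~\ref{main} from the following result, whose proof is postponed to Section~\ref{sec:tables}.

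\begin{theorem} \label{tables}
Given a table system of size $s$, one can construct in time $2^{O(s)}$ a gated instance with $O(s)$ pairs, $O(s)$ holes and total capacity $2^{O(s)}$ that has a solution if and only if the system does.
\end{theorem}

We also need the permutation network of Bene\v{s}~\cite{benes} and Waksman~\cite{waksman}. Routing networks are a familiar tool for lower bounds of this type; see~\cite{marx,cdnw}. A \emph{switch in direction $i$} is a permutation of $\{0,1\}^q$ that changes no coordinate other than the $i$th.

\begin{lemma} \label{benes}
Every permutation of $\{0,1\}^q$ is a product of $2q-1$ switches, with directions $1,2,\dots,q,\dots,2,1$. They can be found in time polynomial in $2^q$.
\end{lemma}

In \emph{positive 1-in-3-SAT}, each clause consists of three variables, and exactly one of them must be true. The usual reduction from $3$-SAT~\cite{schaefer} increases the number of clauses by a constant factor. So, under ETH, instances with $N$ clauses cannot be solved in time $2^{o(N)}$.

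\begin{lemma} \label{sat}
An instance of positive 1-in-3-SAT with $N$ clauses can be converted in polynomial time to an equivalent table system of size $O(\sqrt{N\log N})$.
\end{lemma}

\begin{proof}
By adding clauses on new variables, we may assume that $N=2^{q-2}$ with $q$ large. Put $t:=\lfloor (q+\log_2 q)/2\rfloor\le q-2$ and $b:=2^t$. We view an array of bits indexed by $\{0,1\}^q$ as $2^{q-t}$ \emph{rows} in $\{0,1\}^b$, where the first $t$ coordinates give the place within a row. Thus
\[
b=O(\sqrt{N\log N}) \quad\text{and}\quad 2^{q-t}=O(\sqrt{N/\log N}).
\]

Index the clauses by the first $q-2$ coordinates. Use three of the four values of the last two coordinates for the three occurrences in a clause. Let $\sigma$ be a permutation of $\{0,1\}^q$ that has the occurrences of each variable as a cycle, and fixes the unused indices. The formula is satisfiable if and only if there is an array $X$ such that
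\begin{enumerate}[(a)]
\item $X$ is invariant under $\sigma$; and
\item each of $2^{q-t-2}$ specified triples of rows adds up to the all-ones vector $\one$.
\end{enumerate}
Here and below, vectors are added coordinatewise over the integers.

Let $\rho$ rotate the first $t$ coordinates of an index by one step, and let $\eta$ flip the first coordinate. Both act on the places $\{0,\dots,b-1\}$ of a row, and hence on $\{0,1\}^b$. For a vector $x$, write $[x]:=\sum_j x_j4^j$, and set $D:=4^b$. Our five tables are given by
\[
T_{\mathrm{low}}:\ \delta_j=4^j, \qquad
T_{\mathrm{high}}:\ \delta_j=D4^j, \qquad
T_\pi:\ \delta_j=D4^j+4^{\pi(j)}
\]
for $\pi\in\{\mathrm{id},\rho,\eta\}$. They have height $4b$. Their values are $[x]$, $D[x]$ and $D[x]+[\pi x]$ respectively, for $x\in\{0,1\}^b$. We represent a vector $x\in\{0,1\}^b$ by a variable with value $[x]$ in $T_{\mathrm{low}}$.

\begin{claim} \label{express}
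Each of the following conditions on vectors in $\{0,1\}^b$ can be expressed with $O(1)$ equations and auxiliary variables:
\begin{enumerate}[\rm (i)]
\item $x+y+z=\one$, or $x=y+z$, or $x=y$;
\item $z$ agrees with $y$ on a prescribed set of places, and with $x$ on all other places;
\item $y=\pi x$, for $\pi\in\{\rho,\eta\}$.
\end{enumerate}
\end{claim}

\begin{proof}[Subproof]
There are no carries when three values are added in base $4$, so our equations hold digit by digit. This gives $x+y+z=\one$. It also gives a zero vector, from $x+y+z=0$, and hence every condition $x+y=\mu$ with $\mu\in\{0,1\}^b$ constant. In particular we can introduce the complement $x^*:=\one-x$. Now $x=y+z$ is the condition $x^*+y+z=\one$, and $x=y$ is a special case. This proves (i).

For (ii), let $\mu$ be the indicator vector of the prescribed set. The condition $u\le\mu$ says that $u+v=\mu$ for some vector $v$. Write $x=x'+x''$ and $y=y'+y''$ with $x',y'\le\mu$ and $x'',y''\le\one-\mu$, and require $z=x''+y'$.

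For (iii), take auxiliary variables $f$, $g$ and $h$ in $T_{\mathrm{id}}$, $T_\pi$ and $T_{\mathrm{high}}$ respectively, and impose
\[
f+h+[x^*]=(D+1)[\one], \qquad g+h+[y^*]=(D+1)[\one].
\]
The first equation holds exactly when $f=D[x]+[x]$ and $h=D[x^*]$. Given this, the second holds exactly when $g=D[x]+[\pi x]$ and $y=\pi x$.
\end{proof}

Factor $\sigma$ as in Lemma~\ref{benes}. Choose the sense of $\rho$ so that it moves coordinate $i$ to coordinate $i-1$ for $1<i\le t$. A switch in direction $i$ can then be written as $\rho^{-a}\sigma'\rho^{a}$, where $a=\min(i,t)-1$ and $\sigma'$ is a switch in direction $1$ or in a direction greater than $t$. The exponents $a$ of consecutive switches differ by at most one, and the first and last are zero. Hence $\sigma$ is a product of $O(q)$ factors, each of which is $\rho$, $\rho^{-1}$, or a switch of one of these two kinds.

Introduce variables for the rows of $X$ and of its $O(q)$ successive images under these factors. A factor $\rho^{\pm1}$ is expressed row by row using Claim~\ref{express}(iii). Under a switch in a direction greater than $t$, each new row is obtained from two old rows as in Claim~\ref{express}(ii). Under a switch in direction $1$, it is obtained in the same way from an old row $x$ and from $\eta x$. Finally, use Claim~\ref{express}(i) to state (b), and to state that the last array equals $X$, which is (a).

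There are $O(q2^{q-t})=O(\sqrt{N\log N})$ variables and equations, and the height is $4b=O(\sqrt{N\log N})$.
\end{proof}

\begin{againmain}
Assuming ETH, no algorithm solves the disjoint paths problem for $k$ pairs in an $n$-vertex planar graph in time $(2^kn)^{o(k/\log k)}$. This remains true for graphs of maximum degree $3$ whose terminals have degree $1$.
\end{againmain}

\begin{proof}
Take an instance of positive 1-in-3-SAT with $N$ clauses, and put $s:=\sqrt{N\log N}$. Apply Lemma~\ref{sat}, Theorem~\ref{tables} and Theorem~\ref{gates} in turn. In time $2^{O(s)}=2^{o(N)}$, we obtain an equivalent planar instance of the stated form with $k=O(s)$ and $n=2^{O(s)}$. An algorithm as in the theorem would solve it in time
\[
\bigl(2^{O(s)}\bigr)^{o(s/\log s)}=2^{o(s^2/\log s)}=2^{o(N)},
\]
contrary to ETH.
\end{proof}

We have not been able to remove the factor $\log k$. Our gated instances are specified by $O(k^2)$ bits, while a formula with $N$ clauses generally takes about $N\log N$ bits to write down. So a tight bound seems to require a different encoding.

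\begin{conjecture}
Assuming ETH, the planar disjoint paths problem cannot be solved in time $2^{o(k^2)}n^{O(1)}$.
\end{conjecture}

\section{Table Systems on Surfaces} \label{sec:tables}
It remains to prove Theorem~\ref{tables}.

\begin{againtables}
Given a table system of size $s$, one can construct in time $2^{O(s)}$ a gated instance with $O(s)$ pairs, $O(s)$ holes and total capacity $2^{O(s)}$ that has a solution if and only if the system does.
\end{againtables}

\begin{proof}
Let the tables be $T_1,\dots,T_5$, of height $B$. By adding unused variables, we may assume that each table has an odd number of variables. Let the variables be $x_1,\dots,x_m$. We may also assume that no equation has a right side exceeding the largest possible value of its left side, since otherwise we can output a fixed instance with no solution. Put
\[
M:=8m \quad\text{and}\quad \Lambda:=M2^B.
\]

We begin by writing the tables into the word carried by a channel.

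\begin{claim} \label{word}
There is a gated instance $I_1$ with a channel $R_1$ carrying a word $w$, together with distinct pairs $a_1,\dots,a_m$ and integers $o_1,\dots,o_m\ge0$, such that the following holds for each $i$. For every possible value $v$ of $x_i$, the letter $a_i$ occurs in $w$ at some position in the interval
\[
(o_i+Mv,\ o_i+Mv+m],
\]
and every occurrence of $a_i$ is in one of these intervals. The instance has $O(B+m)$ pairs, holes and gates, and all capacities are $O(\Lambda)$.
\end{claim}

\begin{proof}[Subproof]
Call a word \emph{blank} if it contains none of $a_1,\dots,a_m$. Start from a disk with one pair, whose terminals are separated by two gates of capacity $1$. The rectangle between the gates carries a word of length $1$. Applying Lemma~\ref{operations}(iii) $O(\log\Lambda)$ times, and then Lemma~\ref{operations}(i), we obtain a channel carrying a blank word of length $32\Lambda$.

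We now treat the tables in order. Just before $T_\tau$ is treated, the current word will have the form $PJJ'$, where $J$ and $J'$ are blank words of length $2^{5-\tau}\Lambda$ and $P$ contains no $a_i$ belonging to $T_\tau,\dots,T_5$. For $\tau=1$ this holds with $P$ empty.

Let $T_\tau$ be $\delta_0,\dots,\delta_{b-1}$, and put $d_j:=M\delta_j$. Let $K$ be the number of variables of $T_\tau$. Use Lemma~\ref{operations}(ii) to insert, between $J$ and $J'$, a new pair $a_i$ for each of these variables $x_i$. Let $Z_0$ be the inserted word. A \emph{block} is a copy of $Z_0$ or $\overline{Z_0}$.

For $j=0,\dots,b$ we construct a channel whose word begins with $PJZ_jJ_j$, where
\begin{itemize}
\item $J_j$ is blank and $|J_j|=|J|$;
\item $|Z_j|=K+d_0+\dots+d_{j-1}$; and
\item $Z_j$ is blank apart from $2^j$ blocks, and the numbers of letters of $Z_j$ preceding these blocks are the subset sums of $d_0,\dots,d_{j-1}$.
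\end{itemize}
For $j=0$, take $J_0:=J'$. Suppose that we have this channel for some $j<b$. The number $d_j-|Z_j|-1$ is even, because $K$ is odd and $M$ is even. It is at least $M-K-1\ge0$ by the definition of a table, and it is less than $\Lambda\le|J_j|$. So $J_j$ has a proper prefix $Y$ of length $(d_j-|Z_j|-1)/2$. By Lemma~\ref{operations}(i) we pass to the word $PJZ_jY$, and by Lemma~\ref{operations}(iii) we pass to
\[
PJ\,Z_jY\,y\,\overline{Y}\,\overline{Z_j}\ \overline{J}\,\overline{P}.
\]
Set $Z_{j+1}:=Z_jY\,y\,\overline{Y}\,\overline{Z_j}$ and $J_{j+1}:=\overline{J}$. Exactly $d_j$ letters of $Z_{j+1}$ precede $\overline{Z_j}$, so $Z_{j+1}$ has the required length. A block preceded by $r$ letters in $Z_j$ is preceded by $|Z_j|-K-r$ letters in $\overline{Z_j}$, and this is the complementary subset sum. So the blocks of $Z_{j+1}$ are in the required places.

At the end, pass to the prefix $PJZ_bJ_b$, using Lemma~\ref{operations}(i) if it is a proper prefix. Set $o_i:=|PJ|$ for each variable $x_i$ of $T_\tau$. The letters $a_i$ of this table now occur as claimed, and those of earlier tables still occur only in the unchanged prefix $P$. The two halves of $J_b$ serve as $J$ and $J'$ for the next table.

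Each table increases the length of the word by $|Z_b|\le2\Lambda$. Hence all words in the construction have length $O(\Lambda)$. We have used Lemma~\ref{operations} $O(\log\Lambda+B+m)=O(B+m)$ times.
\end{proof}

Let $W:=|w|$. Next we let each $a_i$ select one of its strands. Refine $I_1$ in $R_1$ as follows.
\begin{itemize}
\item For each $i$, make a hole $H_i$ in the left third of $R_1$ and a hole $H_i'$ in the right third.
\item Require $a_i$ to visit $H_i$.
\item Add a pair $z_i$, with one terminal on $H_i$ and the other on $H_i'$.
\item In the middle third, add two gates of capacity $W+m$ from bottom to top.
\end{itemize}
Call the result $I_2$, and let $R_2$ be the rectangle between the two new gates.

The paths of $z_1,\dots,z_m$ stay in $R_1$. These $m$ paths and the $W$ strands of $R_1$ must all cross both new gates, so each does so exactly once. Thus $R_2$ is a channel of width $W+m$, and every $z_i$ is simple for it. For a solution of $I_2$, let $p_i$ be the position of the strand of $z_i$ in $R_2$. We say that the solution \emph{encodes} the assignment $(v_1,\dots,v_m)$ if, for all $i$, $v_i$ is a possible value of $x_i$ and
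\begin{equation} \label{encode}
o_i+Mv_i<p_i\le o_i+Mv_i+2m.
\end{equation}

\begin{claim} \label{select}
Every solution of $I_2$ encodes an assignment, and every assignment is encoded by some solution of $I_2$.
\end{claim}

\begin{proof}[Subproof]
Take a solution of $I_2$. In the induced solution of $I_1$, the path of $a_i$ meets $H_i$ along one of its strands in $R_1$. Let $p$ be the position of this strand. By Claim~\ref{word}, we have $o_i+Mv_i<p\le o_i+Mv_i+m$ for some possible value $v_i$. The path of $z_i$ starts on $H_i$, so it lies in lane $p-1$ or lane $p$ of $R_1$. At most $m-1$ of the other added paths are below it. Hence $p\le p_i\le p+m$, which gives~\eqref{encode}.

Conversely, let an assignment be given. Take a solution of $I_1$, with its strands in $R_1$ drawn horizontally. For each $i$, choose a strand of $a_i$ in the interval corresponding to $v_i$, and make a small hole on it in the left third of $R_1$. Place three terminals on this hole, in the same cyclic order as on $H_i$, with the two visiting terminals on the strand. The third terminal faces one of the two adjacent lanes. From it, draw a path along that lane to a small hole in the right third. These $m$ paths can be drawn disjointly, since a lane contains at most two of them, one starting from each of its sides. Finally, apply a homeomorphism of $R_1$ that is the identity on its boundary and on its middle third, and takes the small holes and their terminals to the holes $H_i$ and $H_i'$ and their terminals. This gives a solution of $I_2$, and it encodes the given assignment by the calculation above.
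\end{proof}

Consider an equation $x_i+x_j+x_l=c$, and put $c':=o_i+o_j+o_l+Mc$. If a solution encodes $(v_1,\dots,v_m)$, then~\eqref{encode} gives
\[
0<p_i+p_j+p_l-c'-M(v_i+v_j+v_l-c)\le 6m.
\]
Since $M>6m$, the assignment satisfies the equation if and only if
\begin{equation} \label{window}
c'+1\le p_i+p_j+p_l\le c'+6m.
\end{equation}
Our assumption on $c$ ensures that $c'<3W$. So each of the two inequalities in~\eqref{window} is of the form treated by Lemma~\ref{sum} or its mirror image, with a non-negative constant that is $O(\Lambda)$.

Divide $R_2$ by vertical gates of capacity $W+m$ into one cell for each of these inequalities, and put two such gates between consecutive cells so that the cells are disjoint. Each cell is a channel. Every strand of $R_2$ passes through the cells once each, in order, and has the same position in all of them. Working from left to right, apply Lemma~\ref{sum} or its mirror image in each cell. When a pair $z_i$ has been subdivided by visits, its last piece is simple for the cells further right, and we use that piece in place of $z_i$. Let $I_3$ be the final instance.

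A solution of $I_3$ induces a solution of $I_2$, which satisfies all the inequalities by Lemma~\ref{sum}(i). By Claim~\ref{select} it encodes an assignment, and this assignment solves the system. Conversely, a solution of the system is encoded by a solution of $I_2$ that satisfies all the inequalities. By Lemma~\ref{sum}(ii), this can be changed, one cell at a time, to a solution of $I_3$.

The instance $I_3$ has $O(s)$ pairs, holes and gates, and each capacity is $O(\Lambda)=2^{O(s)}$. Every step of the construction is explicit, so it can be carried out in time $2^{O(s)}$.
\end{proof}

\end{document}
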